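# Higher-genus mirror symmetry and the conifold gap for anticanonical threefolds in Fano fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth anticanonical divisor in a smooth Fano fourfold $Y$ of any Picard rank. We prove, in every genus, the Feynman rule of Bershadsky–Cecotti–Ooguri–Vafa for the Gromov–Witten potentials of $X$. The holomorphic ambiguity lies in a finite-dimensional space of rational functions. Convergence, finite generation and the holomorphic anomaly equations follow. We also prove the conifold gap, with its Bernoulli coefficient, at every simple nonzero eigenvalue of quantum multiplication by $c_1(Y)$. We assume neither a torus action on $Y$ nor semisimplicity.

## 1. Introduction

### 1.1. Previous results

Meurer [Me] counted $6028452$ rational curves on the sextic in $\mathbb P(2,1^4)$, testing one coefficient predicted by mirror symmetry. The genus-zero predictions were later proved [Gi1, LLY, CG].

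In higher genus, mirror symmetry predicts that each potential is a finite Feynman sum of lower-genus terms plus a rational function [BCOV, YY]. It also predicts a universal polar part at the conifold [GV, HKQ]. For compact threefolds, the best results I know are the following.

- The Feynman rule, finite generation and the anomaly equations hold for the quintic, by Chang–Guo–Li [CGL]; see also Guo–Janda–Ruan [GJR]. Lei [Lei] proved them for the weighted hypersurfaces of degrees $6$, $8$ and $10$.
- Chang–Guo–You–Zhang [CGYZ] proved the conifold gap for these four families. For noncompact targets, see [Br, CCFZ].

These four families have one Kähler parameter. The extension to toric complete intersections is described in [CGYZ] as work in progress.

We treat **every smooth anticanonical divisor $X$ in every smooth Fano fourfold $Y$**. This includes threefolds with several Kähler parameters and non-toric examples, such as complete intersections in Grassmannians. It also includes all thirteen smooth hypergeometric families, Meurer's among them: adding a variable of weight one exhibits each as an anticanonical divisor in a smooth Fano fourfold.

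### 1.2. The B-model

Degrees are complex, so $H^{2k}$ has degree $k$. Put $N=c_1(Y)$. Fix a nef basis $D_1,\dots,D_h$ of $H^2(Y)=H^2(X)$, with Novikov variables $q_i$. Let $\mathbb Q[q]$ be the span of the $q^\beta$ with $\beta$ effective, and let $\star$ be the small quantum product on $H^{\rm ev}(Y)$. Introduce a variable $\lambda$, set $\deg\lambda=1$ and $\deg q^\beta=N\beta$, and put
$$\Delta=\det(\lambda-N\star),\qquad \mathcal O=\mathbb Q[q,\lambda,\Delta^{-1}],\qquad \mu=\deg-2 .$$
Define
$$U=H^0(Y)\oplus H^2(Y),\qquad A_0=H^6(Y)\oplus H^8(Y),\qquad V=U\oplus A_0 .$$
The space $V$ carries a symplectic form, a connection and a distinguished section:
$$\omega(a,b)=\int_Y(\mu^{-1}a)\,b,\qquad \nabla=d+\mu(\lambda-N\star)^{-1}\Big(d\lambda-\sum_i d\log q_i\;D_i\star\Big),\qquad \varpi=\lambda-N .$$
This is a form of Dubrovin's second structure connection [Du]; compare [IMM]. Direct calculation gives
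$$\nabla\omega=0,\qquad \nabla\varpi=-d\lambda+\sum_i D_i\,d\log q_i .$$
Thus $\nabla\varpi$ identifies the tangent space of the $(q,\lambda)$-space with the Lagrangian $U$. The section $\varpi$ plays the role of the holomorphic three-form of the mirror.

### 1.3. Amplitudes

In Section 2 we construct a horizontal symplectic isomorphism $\mathcal P:V\to H^{\rm ev}(X)$ near $q=0$. Write $\mathcal P\varpi=x^0+\sum x^iD_i+\cdots$. Then $t^i=x^i/x^0$ is the usual mirror map. Let $F_g(t)$ be the genus $g$ Gromov–Witten potential of $X$, including its classical terms, and put
$$\mathcal F_g=(x^0)^{2-2g}F_g(t)+\delta_{g,1}\Big(1-\frac{\chi(X)}{24}\Big)\log x^0 .$$
For $2g-2+n>0$, let $\mathcal F_{g,n}\in\operatorname{Sym}^nU^*$ be the $n$th derivative of $\mathcal F_g$ in the coordinates $x^0,\dots,x^h$.

For $S\in\operatorname{Sym}^2U$, let $(S\cdot\mathcal F)_{g,n}$ be the sum over stable graphs of genus $g$ with $n$ legs. Each graph has weight $1/|\mathrm{Aut}|$, the tensors $\mathcal F_{g_v,n_v}$ at its vertices, and $S$ on its edges. One has $S\cdot(S'\cdot\mathcal F)=(S+S')\cdot\mathcal F$.

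Two Lagrangian complements $A,A'$ of $U$ determine a *propagator* $S=S(A,A')\in\operatorname{Sym}^2U$ by
$$A'=\{\alpha+S(\omega(\cdot,\alpha)):\alpha\in A\}.$$
Put $A_\infty=\mathcal P^{-1}(H^4(X)\oplus H^6(X))$. The BCOV amplitudes in the polarization $A$ are
$$\mathcal F^A=S(A_\infty,A)\cdot\mathcal F .$$

We use two standard formal properties [ABK, CI]. First, if $A$ is flat, then $\mathcal F^A_{g,n+1}$ is the derivative of $\mathcal F^A_{g,n}$ in the coordinates $\omega(\varpi,\alpha)$, where $\alpha$ runs over a flat basis of $A$. Second, for any $A$, homogeneity gives
$$\mathcal F^A_{g,1}(\varpi)=(2-2g)\mathcal F^A_g\quad(g\ge2),\qquad \mathcal F^A_{1,1}(\varpi)=1-\chi(X)/24. \tag{1}$$

### 1.4. Results

**Theorem 1 (Feynman rule).** Let $f_{g,n}=\mathcal F^{A_0}_{g,n}$.

1. All entries of $f_{g,n}$ lie in $\mathcal O$.
2. For $g\ge2$, the function $f_g=f_{g,0}$ is homogeneous of degree $2g-2$, and $\Delta^{Cg}f_g$ is a polynomial for an absolute constant $C$.
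3. If $\Delta$ has no repeated factor, then $\Delta^{2g-2}f_g$ is a polynomial.

So $F_g$ is determined by lower genera and finitely many numbers. For $Y=\mathbb P^4$ we have $\Delta=\lambda^5-5^5q$, and regularity at $\lambda=0$ is the orbifold regularity of [HKQ]. Part 3 also applies, for example, to $\mathbb P^2\times\mathbb P^2$ and $(\mathbb P^1)^4$.

**Corollary.** The series $F_g$ converge on a common neighbourhood of the large-volume limit. They continue to multivalued functions on $\{\Delta\neq0\}$, meromorphic for $g\ge2$. With $S=S(A_0,A_\infty)$, all $\mathcal F_{g,n}$ have entries in the finitely generated differential ring $\mathcal O[S^{IJ}]$. As polynomials in $S$, they satisfy
$$\frac{\partial\mathcal F_g}{\partial S^{IJ}}=\frac12\Big(\mathcal F_{g-1,IJ}+\sum_{g'=1}^{g-1}\mathcal F_{g',I}\,\mathcal F_{g-g',J}\Big).$$

Indeed, $\mathcal F=S\cdot f$, and differentiating in $S$ cuts an edge. Flatness of $A_\infty$ is a Riccati equation for $S$ over $\mathcal O$. The periods converge because $\nabla$ has logarithmic poles at $q=0$.

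**Theorem 2 (conifold gap).** Let $o=(q_0,\lambda_0)$, where $q_0\in(\mathbb C^*)^h$ and $\lambda_0$ is a simple eigenvalue of $N\star$ at $q_0$. The local monodromy around $\Delta=0$ is
$$\gamma\mapsto\gamma+2\pi i\,\omega(\delta,\gamma)\,\delta \tag{2}$$
for a flat section $\delta$. Flat sections orthogonal to $\delta$ are holomorphic at $o$, and $x_c=\omega(\varpi,\delta)$ is a local equation of the discriminant.

Let $A\ni\delta$ be any flat Lagrangian transverse to $U$ at $o$. For every $g\ge2$ there is a constant $\mathsf C_g$ such that
$$\mathcal F_g^A=\mathsf C_g\,x_c^{2-2g}+(\text{a function holomorphic at }o).$$
If $\lambda_0\neq0$, then
$$\mathsf C_g=\frac{B_{2g}}{2g(2g-2)} .$$

The normalization (2) is the usual one: it says that the prepotential is $\frac12x_c^2\log x_c$ plus a holomorphic function.

To compute $\mathsf C_g$ without semisimplicity, we prove a general splitting theorem for cohomological field theories (CohFTs).

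**Theorem 3.** Suppose the Frobenius algebra of a CohFT with flat unit is a product $H_1\times H_2$. Then the CohFT is an $R$-matrix transform of a direct sum of CohFTs on $H_1$ and $H_2$.

We do not determine the finitely many constants left by Theorems 1 and 2, and we do not describe the singularities at multiple eigenvalues.

### 1.5. Method

We realize $X$ as a fixed component of a $\mathbb C^*$-action on an orbifold whose invariants are polynomial. For a suitable $R$-matrix, a dimension count kills every localization graph except the one-vertex graph on $X$. The amplitudes of $X$ then equal correlators of the orbifold, and they inherit the regularity of that $R$-matrix.

The use of a master space follows [CGL] and Fan–Lee [FL]. The idea that the conifold pole cancels against a translated point theory appears in [CGYZ].

## 2. Periods

For a Gromov–Witten theory with dual bases $T_i,T^i$, write
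$$L(z)a=q^{D/z}\Big(a+\sum_i\Big\langle\!\Big\langle a,\frac{T_i}{z-\psi}\Big\rangle\!\Big\rangle_0T^i\Big).$$
This operator intertwines the quantum connection with the trivial connection. Put $\deg z=1$ and $\theta_i=q_i\partial_{q_i}$. Let $\theta_N$ be the combination of the $\theta_i$ with $\theta_Nq^\beta=(N\beta)q^\beta$.

For $Y$, write $L^Y=\sum_\beta q^{\beta+D/z}L_\beta(z)$. Then $L_\beta(z)a$ has degree $\deg a-N\beta$, and it is $O(1/z)$ for $\beta\ne0$. For homogeneous $a\in H^{\rm ev}(Y)$ define
$$\Phi_d(a)=\sum_\beta q^{\beta+D}L_\beta(1)a\;\frac{\Gamma(N+m)}{\Gamma(N)}\,\lambda^{-N-m},\qquad m=N\beta+d+1-\deg a .$$
Comparing coefficients gives
$$\theta_i\Phi_d(a)=\Phi_{d+1}(D_i\star a),\qquad \partial_\lambda\Phi_d=-\Phi_{d+1},$$
$$\Phi_{d+1}\big((\lambda-N\star)a\big)=(d+1-\deg a)\,\Phi_d(a). \tag{3}$$

By the Lefschetz theorems, pushforward identifies $H^{\rm ev}(X)$ with $N\cdot H^{\rm ev}(Y)$, which contains $H^6(Y)\oplus H^8(Y)$. Terms with $m\geq1$ lie in this subspace. If $d=1$ and $a\in V$, the terms with $m\le0$ have cohomological degree at least $3$. We may therefore define
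$$\mathcal P=\Phi_1|_V:V\longrightarrow H^{\rm ev}(X).$$
Give $H^{\rm ev}(X)$ the symplectic form $-\int_X((-1)^{\deg}a)\,b$.

**Lemma 2.1.** The map $\mathcal P$ is a horizontal symplectic isomorphism.

*Proof.* Horizontality follows from (3). Up to the symplectic factor $q^D\lambda^{-N}$, the value of $\mathcal P$ at $q=0$ is
$$1\mapsto\lambda^{-2}(1+N),\qquad D_i\mapsto\lambda^{-1}D_i,\qquad c\mapsto-\lambda(c+Nc),\qquad \mathrm{pt}\mapsto\tfrac12\lambda^2\,\mathrm{pt},$$
where $c\in H^6(Y)=H^4(X)$. This map is symplectic.

The difference between $\omega$ and the pulled-back form is therefore a flat power series with zero constant term. At its lowest nonzero order, $\nabla_{\theta_N}$ acts as a positive integer plus a nilpotent operator. So the difference vanishes. ∎

For $d\ge\deg a$, put $\varphi_d(a)=\mathcal P^{-1}\Phi_d(a)$. By (3), these sections lie in $V\otimes\mathcal O$:
$$\varphi_0(1)=\varpi,\qquad\varphi_1(a)=a,\qquad\varphi_d(a)=-(-\nabla_\lambda)^{d-2}\mu(\lambda-N\star)^{-1}a\quad(d\ge2). \tag{4}$$

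Let $\mathcal H=H^*(X)((z))$. The *order* of an element of $\mathcal H$ is the lowest degree occurring in it. For $\gamma\in V$, put $\gamma_{[d]}=z^{d-\deg}\mathcal P\gamma$, an element of degree $d$.

Let $L^X$ be the operator $L$ of $X$ at the point $t$. The genus-zero mirror theorem [CG] says that $\varpi_{[0]}=x^0L^X1$. Hence the even part of the graded lattice $L^XH^*(X)[[z]]$ has pieces
$$\langle\varpi\rangle,\quad U,\quad\varpi^\perp,\quad V\qquad\text{in degrees }0,\ 1,\ 2,\ \ge3. \tag{5}$$

## 3. Frames and the splitting theorem

### 3.1. Frames

Let $\Omega$ be a CohFT with flat unit on a superspace $(H,\eta)$. Give $E=H[[z]]$ the pairing $(a,b)=\eta(a(-z),b(z))$. A *frame* is an even operator $R=1+O(z)$ preserving this pairing. It *contains* $b\in E$ if $b\in R(H)$.

The CohFT $\Omega^R$ is the usual sum over stable graphs with vertices $\Omega$. Its legs, edges and extra legs carry, respectively,
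$$R(-\psi)a,\qquad\frac{\eta^{-1}-(R(-\psi)\otimes R(-\psi'))\eta^{-1}}{\psi+\psi'},\qquad\psi\,(1-R(-\psi)1). \tag{6}$$
It has a flat unit and the same algebra as $\Omega$, and $(\Omega^R)^{R'}=\Omega^{RR'}$ [Gi2, Te, PPZ]. For $v_i\in E$, put
$$\langle v_1,\dots,v_n\rangle_g^R=\int_{\overline{\mathcal M}_{g,n}}\Omega^R_{g,n}\big((R^{-1}v_1)(-\psi_1),\dots,(R^{-1}v_n)(-\psi_n)\big).$$
Each such correlator is a finite sum.

**Lemma 3.1.** Work over a $\mathbb Q$-algebra. Every orthogonal decomposition of $E$ is the image of a constant one under a frame. If even vectors $b_I,b_J^*$ satisfy $(b_I,b_J)=0$ and the matrix $(b_I,b^*_J)$ is invertible, then some frame contains all the $b_I$.

*Proof.* Given the orthogonal projectors $\Pi_i$, put $J=\sum\Pi_i\Pi_i(0)$ and take $R=J(J^\dagger J)^{-1/2}$.

For the second statement, first make the $b_J^*$ dual to the $b_I$. Then replace $b_J^*$ by $b_J^*-\frac12\sum_I(b_I^*,b_J^*)b_I$. These vectors now have constant pairings and span an orthogonal summand. Use the first statement on its complement. ∎

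### 3.2. Proof of Theorem 3

Let $e_1$ be the unit of $H_1$. Over the formal neighbourhood of $0\in H$, consider the operator $z\partial_{e_1}+e_1\star_\tau$. At $z=\tau=0$ its two blocks have eigenvalues $1$ and $0$. Solving order by order in $z$ gives a unique projector that commutes with it and lifts the algebra projector.

Uniqueness and flatness show that this projector is self-adjoint and commutes with the whole quantum connection. At $\tau=0$ we obtain an orthogonal decomposition $E=E_1\oplus E_2$, which we call *canonical*. It depends holomorphically on parameters whenever $\Omega$ and $e_1$ do.

We prove that **$\Omega^R$ is a direct sum for every frame with $R(H_i)\subset E_i$.** Replace $\Omega$ by $\Omega^R$. Call a list of inputs from $H_1\cup H_2$ *mixed* if both summands occur.

*Genus zero.* The decomposition is flat. So every tangent space to Givental's cone is the sum of its intersections with $H_1((z))$ and $H_2((z))$. By uniqueness of Birkhoff factorization, the fundamental solution is block diagonal. Every operator of big quantum multiplication is then block diagonal, so all mixed primary correlators vanish.

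A tree with mixed inputs has a mixed vertex, and the strata span the homology of $\overline{\mathcal M}_{0,n}$. Thus all mixed classes vanish in genus zero. In particular, $e_1$ is a flat unit for the genus-zero theory on $H_1$.

*Higher genus.* Let $g\ge1$, and assume that mixed classes vanish in smaller genus. Take inputs $a_1\in H_1$, $a_2\in H_2$ and $a_3,\dots,a_n\in H_1\cup H_2$. Put
$$\Theta=\Omega_{g,n+k}(a_1,\dots,a_n,e_1,\dots,e_1),\qquad k>2\dim\mathcal M_{g,2}.$$
By the gluing axioms, $\Theta$ restricts to zero on every boundary divisor, except possibly those with an unmixed rational tail.

For $i=1,2$ and a new marking $j$, let $Z_{ij}$ be the pullback from $\overline{\mathcal M}_{g,\{1,2,j\}}$ of the divisor where $i$ and $j$ collide. Put
$$Z=\prod_j(Z_{1j}-Z_{2j}).$$
Over $\mathcal M_{g,2}$, this class comes from the $k$th fibre power of the universal curve. Each factor is cohomologically trivial on the fibres, so it lies in the first step of the Leray filtration. By the choice of $k$, the product vanishes over $\mathcal M_{g,2}$. (This is a cohomological version of smash nilpotence [Vo].)

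By [De, 8.2.8], $Z$ is a sum of Gysin images from divisors lying over the boundary of $\overline{\mathcal M}_{g,2}$. A rational tail in such a divisor contains both markings $1$ and $2$. Therefore $Z\Theta=0$. Also $Z_{2j}\Theta=0$, since the tails occurring in $Z_{2j}$ are mixed. Consequently
$$\Theta\prod_jZ_{1j}=0 .$$

Let $\mathrm{fgt}$ forget the new markings. The cycle $\prod_jZ_{1j}$ is supported on divisors with a rational tail containing $1$ and all the new markings, but not $2$. On each such divisor, $\Theta$ agrees with $\mathrm{fgt}^*\Omega_{g,n}(a_1,\dots,a_n)$. For a mixed tail both classes vanish. For an unmixed tail this is the flat-unit property of $e_1$ in genus zero.

Since $\mathrm{fgt}_*\prod_jZ_{1j}=1$, the projection formula gives $\Omega_{g,n}(a_1,\dots,a_n)=0$. ∎

## 4. An orbifold with polynomial invariants

### 4.1. Geometry

Let $\overline W$ be the square-root stack of $\mathrm{Bl}_{X\times0}(Y\times\mathbb P^1)$ along the strict transform of $Y\times0$. Let $W$ be its part over $\mathbb C\subset\mathbb P^1$.

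If $Q$ is the equation of $X$, then
$$W=\{uv=Qw^2\}\subset\mathbb P\times\mathbb C_u .$$
Here $\mathbb P\to Y$ is the $\mathbb P(1,2)$-bundle with fibre coordinates $w,v$. Their divisor classes are $p$ and $\xi=2p+N$.

Let $\mathbb C^*$ act so that $w,v,u$ have equivariant classes $p$, $\xi+\lambda$ and $-\lambda$. The fixed locus $F$ of $W$ has two components:

- $X=\{u=v=0\}$, on which $p=0$ and the normal weights are $-\lambda$ and $\lambda+N$;
- the $\mathbb Z/2$-gerbe $\mathcal Y=\{w=0\}$ over $Y$, on which $p=-(\lambda+N)/2$.

There is one twisted sector, with class $1_{1/2}$ of age $1/2$.

We count only curves contracted to points of $\mathbb P^1$. After inverting $\lambda$, the theory of $\overline W$ is the direct sum of the theory of $W$ and a theory at $Y\times\infty$.

A curve with image $\beta$ in $Y$ and $p$-degree $k\in\frac12\mathbb Z$ has weight $q^\beta y^k$. The class $\xi$ is nef, so $n=N\beta+2k\ge0$. The first Chern class $N+p$ has degree
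$$N\beta+k=\tfrac12(N\beta+n)$$
on this curve. Let $\Lambda$ be the span of the monomials $q^\beta y^k$ with $\beta$ effective and $n\ge0$. It is graded, with finite-dimensional pieces and $\Lambda_0=\mathbb Q$. This positivity is the reason for taking the root.

### 4.2. Genus zero

For $k\in\frac12\mathbb Z$, set
$$P_k=\frac{\prod_{m\le0}(p+mz)}{\prod_{m\le k}(p+mz)}\,1_{\langle-k\rangle},$$
where $m$ runs over $k+\mathbb Z$ and $\langle\cdot\rangle$ is the fractional part. For $j\ge0$ and $a\in H^{\rm ev}(Y)$, put
$$\sigma_j(a)=\sum_{\beta,\;n\ge0}q^{\beta+D/z}\,y^{k+p/z}\,L_\beta(z)a\;P_k\prod_{m=1}^n\frac{\xi+mz}{\xi+\lambda+mz},\qquad k=\frac{n-N\beta-j}2 .$$

**Lemma 4.1.** There are $\tau\in\Lambda\cdot1+\Lambda\cdot1_{1/2}$ and classes $s_j(a)$ with coefficients in $\mathbb Q[q,\lambda,y^{\pm1/2},z]$ such that
$$\sigma_j(a)=L^W_\tau s_j(a),\qquad s_0(1)=1,\qquad s_j(a)\equiv\zeta^j\star s_0(a)\pmod z$$
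for a single class $\zeta$. Over this coefficient ring, the $s_j(a)$ generate the even equivariant Chen–Ruan cohomology of $W$.

*Proof.* We use two known theorems. The extended $I$-function of a toric stack bundle lies on its equivariant Givental cone [JTY]. Its hypergeometric modification by a nef line bundle pulled back from the coarse space restricts to a family on the cone of a smooth zero locus [CG, CCIT].

Apply these to $\mathbb P$, extended by $1_{1/2}$, and to the line bundle $\xi$. The resulting family is
$$I=\sum_j\frac{(y^{1/2}\epsilon)^j}{j!\,z^j}\,\sigma_j(1),$$
where $\epsilon$ is the extension variable and $L_\beta1$ is replaced by the corresponding term of the big $J$-function of $Y$.

Set the extra parameters to zero and expand at $z=\infty$. The coefficients are polynomial in $\lambda$, and $I$ has degree zero. So $I=1+\tau/z+O(z^{-2})$ up to its prefactor, with $\tau$ of the stated form. Thus $I=L_\tau^W1$ at this point.

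The derivative $(z\partial_\epsilon)^jz\partial_aI$ is $y^{j/2}\sigma_j(a)$. It therefore equals $L^W_\tau$ applied to the corresponding covariant derivative. This gives the congruence, with $\zeta$ equal to $y^{-1/2}$ times the $\epsilon$-derivative of the mirror map. The classes $y^{j/2}s_j(a)$ are homogeneous and involve no negative powers of $\lambda$ or $z$. Hence they are polynomial.

Modulo $\Lambda_{>0}$, these classes for $j=0,1,2$ are $a$, $a1_{1/2}$ and $ap$. Those generate over $\mathbb Q[\lambda]$, by the blow-up formula and the surjectivity of $H^{\rm ev}(Y)\to H^{\rm ev}(X)$. The graded Nakayama lemma finishes the proof. ∎

From now on, $\Omega$ is the equivariant CohFT of $\overline W$ at $\tau$, with state space $H$ and $E=H[[z]]$. We multiply $\Omega_{g,n}$ by $(-1)^{g-1}$ and the pairing by $-1$, and do the same for the theories of the fixed loci.

Since $\overline W$ is proper, its pairing is unimodular over $\mathbb Q[\lambda]$ and its invariants are polynomial in $\lambda$. Homogeneity and the positivity of $\Lambda$ then show:
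$$\Omega\text{ is defined over }\mathbb Q[q,\lambda,y^{\pm1/2}]. \tag{7}$$

### 4.3. Localization

Complete $\Lambda$, invert $\lambda$, and expand rational functions of $z$ at $z=0$. Let $\Omega^F$ be the theory of $F$ twisted by the inverse Euler class of its normal bundle.

**Lemma 4.2.** There are a parameter $\tau'$ and a pairing-preserving power series $M(z)$ with $L^W_\tau=L^F_{\tau'}M$. The ancestor correlators of $W$ are given by the graph sum (6), with vertices $\Omega^F_{\tau'}$ and with $M$ in place of $R$.

*Proof.* We follow Givental's resummation of virtual localization [Gi2], as in [CGT]. The only non-fixed invariant curves are the lines joining $X$ to $\mathcal Y$. So the fixed loci are described by the usual graphs [GP, Liu]. Vertices carry $\Omega^F$. An edge with tangent weight $\mathsf w$ is attached to a vertex with the factor $1/(\mathsf w-\psi)$, and $\mathsf w$ is invertible.

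Call a vertex *essential* if it survives stabilization to $\overline{\mathcal M}_{g,n}$. The rest of the graph consists of three kinds of rational trees: tails, trees carrying one marking, and bridges. Summing over them gives insertions $\mathsf T(\psi)$, $\mathsf A(\psi)a$ and $\mathsf D(\psi,\psi')$ at the essential vertices. We include $\tau$ in $\mathsf T$.

The same trees occur in the genus-zero one-point and two-point series. They give the terms in which the descendant markings lie at ends of edges, because there $1/(-z-\psi)=1/(\mathsf w-z)$. A descendant marking on a stable vertex produces only negative powers of $z$. Therefore
$$\mathsf T-z=[-zL^W(-z)1]_+,\qquad\mathsf A=[L^W(-z)]_+,$$
$$\mathsf D=\Big[\frac{\eta^{-1}-(L^W(-z)\otimes L^W(-z'))\eta^{-1}}{z+z'}\Big]_{++}.$$

The remaining terms say that $-zL^W(-z)1$ lies on the cone of $\Omega^F$, and that the vectors $L^W(-z)a$ are tangent to the cone there. This tangent space is the image of power series under $L^F_{\tau'}(-z)$, for some $\tau'$ [Gi3]. This gives $M$.

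Put $\mathsf S=L^F_{\tau'}(-z)^{-1}$. The Kontsevich–Manin relation [Gi2, CG] replaces each vertex by the ancestor theory at $\tau'$. It replaces an insertion $b$ by $[\mathsf Sb]_+$, and the tails by $z+[\mathsf S(\mathsf T-z)]_+$. Since $\mathsf S=1+O(1/z)$, the inner truncations can be dropped.

The legs and extra legs thus become those of (6). The same holds for the edges, because $((\mathsf S\otimes\mathsf S)\eta^{-1}-\eta^{-1})/(z+z')$ has only negative powers. ∎

In the frame $M^{-1}M(0)$, the correlators therefore split over the fixed components. The *$X$-summand* is the twisted theory of $X$ at $\tau'$, with extra insertions $\psi(1-\mathsf c)$, where $\mathsf c=(M(0)1)|_X$. The sum over these insertions converges in the Novikov topology.

### 4.4. The projection to $X$ is rational

Define coefficients $c_m$ and $\tilde c_m$ by
$$\sum c_mx^m=e^{\lambda x/z}(1-x)^{\lambda/z-1},\qquad\sum\tilde c_mx^m=e^{yx^2/z}\sum c_mx^m .$$
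They are polynomials in $\lambda$, $y$ and $1/z$, of degree at most $m/2$ in $1/z$. Put
$$G(n,z)=\sum_mc_m\,(n+1)\cdots(n+m)\,(z/\lambda)^m\ \in\ 1+z\,\mathbb Q[n,\lambda^{-1}][[z]].$$
Watson's lemma, applied to the beta integral, gives $G(n,z)=\prod_{i=1}^n(1+iz/\lambda)^{-1}$ for integers $n\ge0$. By polynomiality in $n$,
$$\frac{G(n,z)}{G(n-1,z)}=G(n,z)\,G(-n,-z)=\frac\lambda{\lambda+nz}. \tag{8}$$

Define
$$K=\lambda^{-1-N/z}\,G(N/z,z)\,L^F_{\tau'}|_X,\qquad\pi v=K\big((Mv)|_X\big)\in\mathcal H .$$
The twisted pairing on $X$ is $\int_Xab/(\lambda(\lambda+N))$. So $K$ is an isometry, by (8).

On $X$, only the terms of $\sigma_j(a)$ with $k\in\mathbb Z_{\geq0}$ survive, and there $P_k=1/(k!z^k)$. Also, (8) gives
$$G(N/z,z)\prod_{i=1}^n\frac{N+iz}{\lambda+N+iz}=\sum_mc_m\,\lambda^{-n-m}\prod_{i=1}^{n+m}(N+iz).$$
Substituting into $\sigma_j(a)$, we obtain
$$\pi s_j(a)=\sum_{m\ge0}\tilde c_m\,\varphi_d(a)_{[d]},\qquad d=\deg a+j+m. \tag{9}$$
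The $m$th term has order at least $\deg a+j+m/2$, so only finitely many terms contribute to each degree.

Put $\mathcal R=\mathcal O[y^{\pm1/2}]$, and identify $\mathcal H^{\rm ev}$ with $V((z))$ through $\mathcal P$. By (4), (9) and Lemma 4.1, **the map $\pi:E^{\rm ev}\to V((z))$ is defined over $\mathcal R$.** So is its adjoint
$$\iota:V((z))\longrightarrow E^{\rm ev}[z^{-1}].$$
The map $\iota$ is an isometry onto the even part of the $X$-summand. It is horizontal in $q$ and $y$, and $\pi\iota=1$.

By (9), $\pi1=\varpi_{[0]}+\cdots$ has no term of negative degree. Hence $\tau'$ has no component in $H^0(X)$: at its lowest Novikov order, such a component would produce a term $z^{-1}\cdot1$.

The twisting class on $\overline{\mathcal M}_{g,n}(X,\beta)$ is $\lambda^{2g-2-N\beta}$ plus classes of positive degree. The virtual dimension is $n$. Counting dimensions and comparing leading terms in $\pi1$ gives
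$$K=\lambda^{-1}L^X+(\text{terms raising the degree}),\qquad x^0=\mathsf c_0/\lambda, \tag{10}$$
where $\mathsf c_0$ is the scalar part of $\mathsf c$.

## 5. The amplitudes of $X$ are correlators of $\overline W$

A *flag* is a pair $(A,\alpha)$, where $A$ is a Lagrangian complement of $U$, $\alpha\in A$, and $\omega(\varpi,\alpha)\ne0$. Put
$$\mathcal B=\langle\alpha\rangle_{[3]}\oplus(A\cap\varpi^\perp)_{[2]}\subset\mathcal H .$$
For $\bar v_i\in U$ and $n\ge1$, put
$$\mathcal G_{g,n}(\bar v_1,\dots,\bar v_n)=\mathcal F^A_{g,n}(\bar v_1,\dots,\bar v_n)+\delta_{g,1}(-1)^n(n-1)!\prod_i\frac{\omega(\bar v_i,\alpha)}{\omega(\varpi,\alpha)}.$$

Consider the degree-preserving frames on $H^*(X)$ that are the identity on $H^3(X)$. They form the unipotent radical of the stabilizer of $\langle\varpi\rangle\subset U$ in $\mathrm{Sp}(V)$. This group acts simply transitively on the pairs $(A,\langle\alpha\rangle)$. So there is a unique such frame $R_A$ with
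$$L^XR_A\big(H^4(X)\oplus H^6(X)\big)=\mathcal B .$$

The next lemma extends the comparison of A-model and B-model Feynman rules in [CGL] to several parameters.

**Lemma 5.1.** In the untwisted CohFT of $X$ at $t$, put $v_i=(L^X)^{-1}\bar v_{i[1]}$. Then
$$(x^0)^{2-2g-n}\langle v_1,\dots,v_n\rangle^{R_A}_g=\mathcal G_{g,n}(\bar v_1,\dots,\bar v_n).$$

*Proof.* For $R_A=1$ this follows from the divisor and dilaton equations. We compare the variations of the two sides under a change of frame. By homogeneity, we may take the base point to have $x^0=1$.

Let $\mathcal A$ be the exponential ancestor potential in a degree-preserving frame. Write its dilaton-shifted argument as
$$t_0\cdot1+(x^iD_i-x^0\psi)+(w_iD^i+w^i\psi D_i+w^0\psi^2)+\cdots,$$
where $D^i\in H^4(X)$ is dual to $D_i$. Write $\partial_I=\partial/\partial x^I$, and restrict to the slice where only the $x^I$ are nonzero. Differentiating the string equation gives, on this slice,
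$$x^0\partial_{t_0}\partial_{w_i}\mathcal A=\hbar^{-1}x^i\mathcal A,\qquad x^0\partial_{t_0}\partial_{w^i}\mathcal A=\partial_i\mathcal A,\qquad x^0\partial_{t_0}\partial_{w^0}\mathcal A=-\partial_0\mathcal A .$$

By (6), infinitesimal degree-preserving frames act on the slice through linear combinations of
$$\hbar\,\partial_i\partial_j,\qquad\hbar(\partial_0\partial_i+\partial_{t_0}\partial_{w^i}),\qquad\hbar(\partial_0^2-2\partial_{t_0}\partial_{w^0}),\qquad x^i\partial_0+\hbar\,\partial_{t_0}\partial_{w_i}.$$
By the three identities, they act on $x^0\mathcal A$ as
$$\hbar\,\partial_i\partial_j,\qquad\hbar\,\partial_0\partial_i,\qquad\hbar\,\partial_0^2,\qquad x^i\partial_0 .$$
The first three generate the Feynman transforms that move $A$: the $U\otimes U$ part of the edge term in (6) is the propagator. The fourth is the linear change of coordinates that moves $\alpha$ inside $A$.

Thus $x^0\mathcal A$ is the exponential generating function of $\mathcal F^A$. In the frame $R_A$, the coordinate $x^0$ is proportional to $\omega(\cdot,\alpha)$. Dividing by it gives the genus-one correction. ∎

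We now work over any field containing $\mathcal R$. We enlarge it, if necessary, so that it also contains the formal series used above.

**Proposition 5.2.** Let $R$ be a frame of $E$ containing $\iota\mathcal B$. Let $v_1,\dots,v_n\in E^{\rm ev}$, $n\ge1$, be in the image of $\iota$. Suppose each $\pi v_i$ has order at least $1$, with degree-one part $\bar v_{i[1]}$. Then
$$\langle v_1,\dots,v_n\rangle^R_g=\mathcal G_{g,n}(\bar v_1,\dots,\bar v_n).$$

*Proof.* *Step 1: a split frame.* By (10) we can factor, degree by degree,
$$(L^XR_A)^{-1}K=K_-K_+ .$$
Here $K_+$ is a power series in $z$, while $K_--1$ is $O(1/z)$ and strictly raises the degree. Both factors are isometries, by uniqueness.

No element of $z^{-1}H^*(X)[z^{-1}]$ has degree greater than $2$. So $K_-$ fixes $H^4(X)\oplus H^6(X)$. Hence the frame $K_+^{-1}K_+(0)$ of the $X$-summand contains $\iota\mathcal B$. It equals $R_A$ up to terms raising the degree. Extend it by any frame on the other summands, and call the result $R_0$.

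The virtual dimension of $\overline{\mathcal M}_{g,n}(X,\beta)$ is $n$, and both $\tau'$ and $\psi(1-\mathsf c)$ have order at least $1$. A degree count in (6) therefore shows the following, for any inputs from the $X$-summand:
$$\langle v_1,\dots,v_n\rangle^{R_0}_g=0\quad\text{if}\quad\sum_i(\operatorname{ord}\pi v_i-1)>0. \tag{11}$$

If all the orders equal $1$, only leading terms contribute. The twist and the factor $\lambda^{-1}$ in (10) give $\lambda^{2g-2+n}$. The dilaton equation gives $\mathsf c_0^{2-2g-n}$. Their product is $(x^0)^{2-2g-n}$. So Lemma 5.1 proves the proposition for $R_0$.

*Step 2: any frame.* Write $R=R_0R'$, and let $\bar{\mathcal B}\subset H$ be the reduction of $\iota\mathcal B$ modulo $z$. Then $R'$ fixes $\bar{\mathcal B}$ pointwise. By unitarity, the extra legs and both slots of the edge term for $R'$ lie in $\bar{\mathcal B}^\perp$.

In the $X$-summand, $\bar{\mathcal B}^\perp$ corresponds to $H^3(X)\oplus H^4(X)\oplus H^6(X)$. All these classes have degree greater than $1$. By (11), an $X$-vertex with an edge or an extra leg contributes zero. The first leg lies on an $X$-vertex and the graph is connected. So only the bare one-vertex graph survives. ∎

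**Lemma 5.3.** Let $\mathcal S$ be $\mathcal R$, or the ring of holomorphic germs at a point with $y\ne0$. Suppose that $A$ is a complement of $U$ over $\mathcal S$, that $\omega(\varpi,\alpha)$ is a unit, and that $\iota\mathcal B$ has coefficients in $\mathcal S$.

1. Some frame over $\mathcal S$ contains $\iota\mathcal B$.
2. If $\bar v\in U\otimes\mathcal S$ and $\iota\bar v_{[1]}$ has coefficients in $\mathcal S$, then $\iota(\bar v_{[1]}+c\,\alpha_{[2]})\in E$ for some $c\in\mathcal S$.

Consequently, $\mathcal F^A_{g,n}(\bar v_1,\dots,\bar v_n)\in\mathcal S$ for such $\bar v_i$ and $n\geq1$.

*Proof.* By (9), the images under $\pi$ of $1$, $s_1(1)$ and $s_0(D_i)$ have leading terms $\varpi_{[0]}$, $1_{[1]}$ and $D_{i[1]}$. The module $A\cap\varpi^\perp$ is dual to $U/\langle\varpi\rangle$. So suitable combinations of these vectors pair with a basis of $\iota\mathcal B$ by a matrix that, modulo $z$, is block triangular with two identity blocks. Lemma 3.1 gives part 1.

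By (5) and (10), $\pi E^{\rm ev}$ contains everything of order at least $3$, the space $(\varpi^\perp)_{[2]}$, and an element $\bar v_{[1]}+(\text{order}\ge2)$. So $c$ exists in the field. The vector $\iota\alpha_{[2]}$ is $z^{-1}$ times a vector that is unimodular modulo $z$. Hence $c\in\mathcal S$.

The last statement follows from Proposition 5.2 and (7). ∎

## 6. Rationality and the gap

### 6.1. Theorem 1, parts 1 and 2

Take $A=A_0$, and $\alpha\in H^6(Y)$ with $\int_YN\alpha=1$. Then $\omega(\varpi,\alpha)=1$. Since $\iota$ is defined over $\mathcal R$, Lemma 5.3 shows that $f_{g,n}$ has entries in $\mathcal R$ for $n\ge1$. These entries do not depend on $y$, so they lie in $\mathcal O$. Formula (1) covers $n=0$.

The scaling $(q^\beta,\lambda)\mapsto(c^{N\beta}q^\beta,c\lambda)$ preserves $\mathcal P(A_0)$ and multiplies each $x^I$ by $c^{-1}$. Hence $f_g$ has degree $2g-2$.

For the pole bound, let $C$ denote absolute constants. By (4) and (9), the degree-$d$ part of $\pi v$ has denominator dividing $\Delta^{2d}$ for polynomial $v$. So the $z^k$ coefficients of the vectors in Lemma 5.3 have denominators dividing $\Delta^{C(k+1)}$.

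The frame is built from these vectors by a bounded number of operations: sums, products, and inverses or square roots of series $1+O(z)$. So its $z^k$ coefficient has denominator dividing $\Delta^{Ck}$. In a genus $g$ one-point correlator, the total $z$-order used is at most $3g-2$. This proves part 2.

### 6.2. The conifold

Near $o$, let $\nu(q)$ be the simple eigenvalue and $\varepsilon$ its idempotent. In this subsection, $(\cdot,\cdot)_Y$ is the Poincaré pairing of $Y$. We have $(\varepsilon,1)_Y=(\varepsilon,\varepsilon)_Y\ne0$.

Take the $\varepsilon$-diagonal entry of the identity $\theta_i(N\star)=D_i\star+[D_i\star,\mu]$. It shows that $D_i\star\varepsilon=(\theta_i\nu)\varepsilon$. So $\nabla$ has a logarithmic pole along $\lambda=\nu$, with residue
$$a\longmapsto\frac{(\varepsilon,a)_Y}{(\varepsilon,\varepsilon)_Y}\,\mu\varepsilon=\frac{\omega(\mu\varepsilon,a)}{(\varepsilon,\varepsilon)_Y}\,\mu\varepsilon .$$
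This residue is nilpotent of rank one.

The local normal form of a logarithmic connection now gives (2), where $\delta=i\mu\varepsilon/\sqrt{(\varepsilon,\varepsilon)_Y}$ on the discriminant. It also shows that flat sections in $\delta^\perp$ are holomorphic and frame a subbundle. On the discriminant,
$$x_c=0,\qquad\partial_\lambda x_c=i\sqrt{(\varepsilon,\varepsilon)_Y}\neq0. \tag{12}$$
In particular $\delta\notin U$, so Lagrangians $A$ as in Theorem 2 exist.

Let $\gamma\in\delta^\perp$ be flat. Then
$$\omega(\varphi_2(a),\gamma)=-\big((\lambda-N\star)^{-1}a,\gamma\big)_Y$$
is holomorphic, because $(\varepsilon,\gamma)_Y$ vanishes on the discriminant. Differentiating in $\lambda$ shows that every $\omega(\varphi_d(a),\gamma)$ is holomorphic. By (9) and Lemma 4.1,
$$\iota\gamma_{[d]}\text{ is holomorphic at }o\text{ for every holomorphic section }\gamma\text{ of }\delta^\perp. \tag{13}$$

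Choose a flat basis $\alpha^0,\dots,\alpha^h=\delta$ of $A$ with $\omega(\varpi,\alpha^0)\neq0$ at $o$. By transversality, the periods $x_A^I=\omega(\varpi,\alpha^I)$ are local coordinates, and $x_A^h=x_c$.

Since $A\subset\delta^\perp$, statement (13) lets us apply Lemma 5.3 to holomorphic germs at $o$. For $I\ne h$, the vector field $\partial/\partial x_A^I$ is a section of $U\cap\delta^\perp$. Hence
$$\partial\mathcal F_g^A/\partial x_A^I\ \text{ is holomorphic for }I\ne h .$$
Together with (1), this shows that $(x_c\partial_{x_c}+2g-2)\mathcal F^A_g$ is holomorphic for $g\ge2$.

By Theorem 1(1), $\mathcal F_g^A$ is meromorphic at $o$. Its Laurent expansion in $x_c$ therefore contains no negative power other than $x_c^{2-2g}$. The coefficient of that power is independent of the other coordinates. This proves Theorem 2, apart from the value of $\mathsf C_g$.

### 6.3. Theorem 1, part 3

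The same argument shows that $\mathcal F^A_{1,1}$ has at most a simple pole. So does the Yukawa coupling $\mathcal F_{0,3}$, which is a block of the connection matrix. Differentiating, we see that every $\mathcal F^A_{g,n}$ has a pole of order at most $2g-2+n$.

This bound is additive over the vertices of a graph, and $S(A,A_0)$ is holomorphic at $o$. So $f_g$ has a pole of order at most $2g-2$ at $o$. If $\Delta$ has no repeated factor, this applies at a general point of each component of the discriminant. Since $\Delta$ is monic in $\lambda$, it follows that $\Delta^{2g-2}f_g\in\mathbb Q[q,\lambda]$. ∎

## 7. The leading coefficient

Assume $\lambda_0\ne0$. Choose $y_0\notin\{0,\lambda_0/2\}$ and work near $(o,y_0)$, in the summand of $\Omega$ belonging to $W$.

### 7.1. Exactly one point collides with $X$

Put $\mathcal E=z\theta_N+2zy\partial_y$. Comparing coefficients gives
$$z\partial_y\sigma_j=\sigma_{j+2},\qquad z\theta_N\sigma_j(a)=\sum_\beta q^\beta\sigma_{j+N\beta}\big((N\star)_\beta a\big),$$
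$$\big(\mathcal E+(j+1)z+\lambda\big)\sigma_{j+1}=\big(\mathcal E+(j+1)z\big)\sigma_j .$$
In the last identity, the boundary terms with $n=0$ vanish because $(\xi+\lambda)P_k=0$ for $k<0$.

Modulo $z$, the operator $z\nabla_y$ is thus multiplication by $\zeta^2$. Let $\rho$ be the class by which $z\nabla_{\theta_N}$ acts. Then
$$(1-\zeta)(\rho+2y\zeta^2)=\lambda\zeta .$$

Under $M(0)$, multiplication by $y\zeta^2$ becomes multiplication by $p+y\partial_y\tau'$. So $\zeta$ is nilpotent on the $X$-summand and invertible on the $\mathcal Y$-summand.

On the $\mathcal Y$-summand, the map $a\mapsto\zeta^{-\deg a}s_0(a)$ intertwines $\zeta N\star$ with $\rho$. By Lemma 4.1, it induces a surjection from
$$H^{\rm ev}(Y)[\zeta]\big/\big((1-\zeta)(N\star+2y\zeta)-\lambda\big)$$
onto the even part of that summand. Both spaces have dimension $2\dim H^{\rm ev}(Y)$, so this is an isomorphism.

This determines the characteristic polynomial of $\zeta$, and by (7) the formula holds near $(o,y_0)$. Apart from the $2h+2$ identically zero eigenvalues, exactly one eigenvalue vanishes at $(o,y_0)$. It is the small root of
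$$(\nu-\lambda)+(2y-\nu)\zeta-2y\zeta^2=0 .$$
It has a simple zero along the discriminant, and so does the corresponding eigenvalue $\zeta\nu$ of $\rho$.

Let $E'$ be the even part of the canonical summand (§3.2) for the eigenvalues of $\zeta$ near zero. It is holomorphic and has rank $2h+3$. It is preserved by the connection in $q$ and $y$, because varying these parameters is a shift of the CohFT, by the divisor equation.

Off the discriminant, the small root defines a canonical summand $E_{\rm pt}\subset E'$ of rank one. Its algebra has no odd part: two odd elements with nonzero pairing would have invertible product, although each squares to zero. The vectors $\iota\gamma_{[d]}$, $\gamma\in V$, are flat in $y$, so they have no component in a summand where $\zeta$ is invertible. Hence
$$E'[z^{-1}]=\iota V((z))\oplus E_{\rm pt}[z^{-1}].$$

The flow of $\theta_N$ is transverse to the discriminant, since $\theta_N\nu=\nu\ne0$. Choose a coordinate $s$ along its flow lines, vanishing on the discriminant, such that $z\nabla_s$ has eigenvalue $s$ on $E_{\rm pt}/zE_{\rm pt}$.

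### 7.2. A generator of the point summand

Use Lemma 3.1 to complete a basis $b_I$ of $\iota\mathcal B$ to a holomorphic frame $b_I,b_I^*,e_0$ of $E'$. Here $e_0$ has norm $1$ and is orthogonal to the other vectors. Extend this to a holomorphic frame $R$ of $E$.

The $b_I$ span the flat isotropic submodule $\mathcal I=\iota A((z))$. Modulo $\mathcal I$, the operator $z\nabla_s$ multiplies $e_0$ by a series $s+O(z)$, which is even in $z$ by unitarity. After rescaling $e_0$ by a holomorphic unitary series, we may assume that $z\nabla_se_0\equiv se_0\pmod{\mathcal I}$.

Dividing by $s$ with remainder, order by order in $z$, we find a holomorphic $\tilde e\in e_0+\mathcal I$ such that
$$z\nabla_s\tilde e=s\tilde e+\vartheta,\qquad\vartheta\in\mathcal I,\quad\nabla_s\vartheta=0 .$$
Put
$$e=\tilde e+\mathsf m(z)\,\vartheta,\qquad\mathsf m(z)=\sum_{k\ge0}(-1)^k(2k-1)!!\,\frac{z^k}{s^{2k+1}} .$$
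Then $z\nabla_se=se$ and $(e,e)=1$. The operator $z\nabla_s-s$ is injective on the $X$-summand, so $e$ generates $E_{\rm pt}$.

We now determine $\vartheta$ from the monodromy. Let $v$ be a flat section of the even $X$-summand. Expand it in a holomorphic basis consisting of a flat basis of $\mathcal I$, the vector $\tilde e$, and vectors dual to the flat basis and orthogonal to $\tilde e$.

The coefficients of the dual vectors are constant. Since $(e,v)=0$, the coefficient of $\tilde e$ is $-\mathsf m(-z)(\vartheta,v)$. So the $\mathcal I$-component of $v$ has $s$-derivative
$$z^{-1}\mathsf m(-z)(\vartheta,v)\,\vartheta+(\text{holomorphic}).$$
The monodromy is therefore $v\mapsto v+2\pi i\,z^{-1}(\vartheta,v)\vartheta$.

On the other hand, $(\delta_{[2]},\gamma_{[1]})=-\omega(\delta,\gamma)$. Comparison with (2) gives
$$\vartheta=\kappa(z)\,\iota\delta_{[2]},\qquad\kappa(z)\kappa(-z)=-1,$$
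where $\kappa$ is a power series independent of $s$.

Let $\mathbf 1\in E'$ be the image under $R$ of the unit of $E'/zE'$. Write $r(z)=(e,\mathbf 1)=\sum_{k\geq0} r_kz^k$. The series $(\iota\delta_{[2]},\mathbf 1)$ is holomorphic and equals $x_c/z+O(z^0)$. Hence
$$r_k=\kappa(0)\,(2k+1)!!\;x_c\,s^{-2k-3}\,\big(1+O(s)\big),\qquad\kappa(0)^2=-1. \tag{14}$$

### 7.3. Cancellation

Write $z\mathbf 1=v_X+zr(z)e$, with $v_X$ in the $X$-summand. The correlator $\langle z\mathbf 1\rangle^R_g$ is holomorphic, by (7). By Proposition 5.2 and (1),
$$\langle v_X\rangle_g^R=(2-2g)\mathcal F^A_g .$$

To compute the other term, work off the discriminant. Choose a frame $R_1$ that contains $e$ and the $b_I$, and that agrees with $R$ on the complement of $E'$. By §3.2, $\Omega^{R_1}$ has the point theory as a direct summand.

Expand $\langle zre\rangle^R_g$ as a graph sum over $\Omega^{R_1}$. As in Proposition 5.2, the edges and extra legs involve only $e$ and the $b_I$. A vertex outside the point summand therefore has all its inputs in $\iota\mathcal B[[z]]$, and it vanishes by Proposition 5.2.

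The $e\otimes e$ part of the edge term is also zero, because $(e,b_I)=0$ and $(e,e_0)=1$. So only one point vertex remains. By the dilaton equation,
$$\langle zre\rangle_g^R=(2-2g)F_g^{\rm pt},$$
where $F^{\rm pt}_g$ is the genus $g$ potential of the point summand at the dilaton-shifted argument $-\psi\,r(-\psi)$. We have shown that
$$\mathcal F^A_g+F_g^{\rm pt}\ \text{ is holomorphic.} \tag{15}$$

By Teleman's classification [Te], the point summand is a rank-one topological theory transformed by a scalar frame $R_{\rm pt}(z)$. This scalar frame is constant along each $s$-line.

To see this, use the Kontsevich–Manin relation [Gi2]: potentials at nearby points differ by the quantized parallel transport. Since $z\nabla_se=se$, parallel transport on the point summand is multiplication by $\exp(\pm(s^2-s_0^2)/2z)$. By the string equation, its quantization changes the exponential potential only by a constant factor.

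It follows that $r_0^{2g-2}F_g^{\rm pt}$ is a universal polynomial in the $r_k/r_0$ and the coefficients of $R_{\rm pt}$. It has weight $3g-3$, where a $z^k$ coefficient has weight $k$. By (14), the most singular terms are those not involving $R_{\rm pt}$. So
$$F_g^{\rm pt}=(r_0s^3)^{2-2g}\,\big(k_g+O(s)\big)=(-1)^{g-1}x_c^{2-2g}\,\big(k_g+O(s)\big),$$
where
$$k_g=\sum_n\frac1{n!}\int_{\overline{\mathcal M}_{g,n}}\prod_{i=1}^n\sum_{k\ge1}(-1)^{k+1}(2k+1)!!\,\psi_i^{k+1}.$$
By (15), $\mathsf C_g=(-1)^gk_g$. In particular, $\mathsf C_g$ does not depend on $Y$ or on $o$.

### 7.4. The universal number

The number $k_g$ is the integral over $\overline{\mathcal M}_g$ of the Kazarian–Norbury class. It is the genus $g$ free energy of the spectral curve $x=z^2/2$, $y=z/(z^2+1)$ [KN, §2.1]. This is the Bessel curve, and $y\,dx$ has residues $\pm i/2$.

The Bessel curve with residues $\pm\ell$ has free energy $-\frac{B_{2g}}{2g(2g-2)}(2\ell)^{2-2g}$ [IKT]. Therefore
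$$k_g=(-1)^g\frac{B_{2g}}{2g(2g-2)},\qquad \mathsf C_g=\frac{B_{2g}}{2g(2g-2)} .$$
This completes the proof of Theorem 2. ∎

Since $\mathsf C_g$ is universal, its value also follows from the quintic case. For $Y=\mathbb P^4$ and $\lambda=1$, formula (12) gives $x_c^2\sim-5(1-5^5q)^2$, and [CGYZ, Theorem 2] gives the same constant. In genus two one can check it directly:
$$k_2=\frac{105}{1152}-45\cdot\frac{29}{5760}+\frac92\cdot\frac7{240}=-\frac1{240}=\frac{B_4}8 .$$

## References

[ABK] M. Aganagic, V. Bouchard, A. Klemm, *Topological strings and (almost) modular forms*, Comm. Math. Phys. 277 (2008).

[BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).

[Br] A. Brini, *Conifold gap and all-genus mirror symmetry for local $\mathbb P^2$*, arXiv:2509.19298.

[CCFZ] J. Chen, L. Chen, B. Fang, Z. Zong, *Conifold gap theorem for topological recursion*, arXiv:2608.11960; *The conifold gap from the x-y swap*, arXiv:2612.09808.

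[CCIT] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *Computing genus-zero twisted Gromov–Witten invariants*, Duke Math. J. 147 (2009); *Some applications of the mirror theorem for toric stacks*, arXiv:1401.2611.

[CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[CGL] H.-L. Chang, S. Guo, J. Li, *Polynomial structure of Gromov–Witten potential of quintic 3-folds*, Ann. of Math. 194 (2021); *BCOV's Feynman rule of quintic 3-folds*, arXiv:1810.00394.

[CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).

[CGYZ] H.-L. Chang, S. Guo, L. You, H. Zhang, *Conifold gap for the quintic threefold*, arXiv:2609.13921.

[CI] T. Coates, H. Iritani, *A Fock sheaf for Givental quantization*, Kyoto J. Math. 58 (2018).

[De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[Du] B. Dubrovin, *On almost duality for Frobenius manifolds*, Amer. Math. Soc. Transl. 212 (2004).

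[FL] H. Fan, Y.-P. Lee, *Towards a quantum Lefschetz hyperplane theorem in all genera*, Geom. Topol. 23 (2019).

[Gi1] A. Givental, *Equivariant Gromov–Witten invariants*, IMRN (1996).

[Gi2] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001); *Semisimple Frobenius structures at higher genus*, IMRN (2001).

[Gi3] A. Givental, *Symplectic geometry of Frobenius structures*, in *Frobenius Manifolds*, Vieweg (2004).

[GJR] S. Guo, F. Janda, Y. Ruan, *Structure of higher genus Gromov–Witten invariants of quintic 3-folds*, arXiv:1812.11908.

[GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[GV] D. Ghoshal, C. Vafa, *$c=1$ string as the topological theory of the conifold*, Nucl. Phys. B 453 (1995).

[HKQ] M.-x. Huang, A. Klemm, S. Quackenbush, *Topological string theory on compact Calabi–Yau: modularity and boundary conditions*, Lecture Notes in Phys. 757 (2009).

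[IKT] K. Iwaki, T. Koike, Y. Takei, *Voros coefficients for the hypergeometric differential equations and Eynard–Orantin's topological recursion, Part II*, J. Integrable Syst. 4 (2019).

[IMM] H. Iritani, E. Mann, T. Mignon, *Quantum Serre theorem as a duality between quantum D-modules*, IMRN (2016).

[JTY] Y. Jiang, H.-H. Tseng, F. You, *The quantum orbifold cohomology of toric stack bundles*, Lett. Math. Phys. 107 (2017).

[KN] M. Kazarian, P. Norbury, *Polynomial relations among kappa classes on the moduli space of curves*, arXiv:2112.11672.

[Lei] P. Lei, *Higher genus Gromov–Witten theory of one-parameter Calabi–Yau threefolds II: Feynman rule and anomaly equations*, arXiv:2412.06527.

[Liu] C.-C. M. Liu, *Localization in Gromov–Witten theory and orbifold Gromov–Witten theory*, arXiv:1107.4712.

[LLY] B. Lian, K. Liu, S.-T. Yau, *Mirror principle I*, Asian J. Math. 1 (1997).

[Me] P. Meurer, *The number of rational quartics on Calabi–Yau hypersurfaces in weighted projective space $\mathbb P(2,1^4)$*, arXiv preprint (1994).

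[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).

[Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).

[Vo] V. Voevodsky, *A nilpotence theorem for cycles algebraically equivalent to zero*, IMRN (1995).

[YY] S. Yamaguchi, S.-T. Yau, *Topological string partition functions as polynomials*, JHEP 07 (2004).
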